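# The expected number of real roots of a random polynomial with arbitrary i.i.d. coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** The asymptotics of the expected number of real roots of $G_n(x)=\sum_{k=0}^n\xi_kx^k$ with i.i.d. coefficients has been known only under regularity assumptions on the coefficient law. We determine it, up to $o(\log n)$, for every nondegenerate law. The answer is a double integral built from the characteristic function, evaluated at an effective degree that depends on the largest coefficient. It is derived from an invariance principle: for every law, replacing the exponents by the points of a Poisson process changes the number of roots by a quantity with bounded moments. For coefficients with logarithmic tails we obtain exact asymptotics, including the $\log\log n$ law conjectured by Kabluchko and Zaporozhets.

## 1. Introduction and statement of results

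### 1.1. Introduction

Consider the random polynomial
$$G_n(x)=\sum_{k=0}^n\xi_kx^k,$$
whose coefficients are independent copies of a real random variable $\xi$ that is not a.s. constant. We write $N_n$ for the number of its real roots. Zeros are counted with multiplicity, and a function that vanishes identically is taken to have none.

Kac [9] proved that $\mathbb EN_n\sim\frac2\pi\log n$ for standard normal coefficients. Erdős and Offord [5] obtained the same for random signs, and Ibragimov and Maslova [7] for all centered laws attracted to the normal law. Under a moment of order greater than two, the error term is bounded (Nguyen, Nguyen and Vu [13]) and converges (Lam and Nguyen [11]).

Heavier tails change the answer. Logan and Shepp [12] found $\mathbb EN_n\sim c(\alpha)\log n$ for symmetric stable laws, and Ibragimov and Maslova [8] treated stable domains of attraction. Shepp and Farahmand [16] computed the constant for one family of laws with logarithmic tails. Kabluchko and Zaporozhets [10] showed that for such tails the roots are governed by the least concave majorant of the points $(k,\log|\xi_k|)$. Without assumptions on the law, $\mathbb EN_n$ can stay bounded (Zaporozhets [18]), and it is always $O(\log n)$, as conjectured by Shepp and proved by Söze [17].

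Each of these asymptotic formulas concerns a law that looks the same at all large scales. A general law may resemble a normal law at some scales, a stable law at others, and a law with logarithmic tails at still others. To our knowledge, no asymptotic formula for $\mathbb EN_n$ has been available in this generality. We give one here, with no assumption on moments, symmetry, smoothness or regular variation.

### 1.2. The expected number of real roots

Let $\varphi$ be the characteristic function of a law with a finite logarithmic moment. Put $\psi_+=1-\varphi^2$, $\psi_-=1-|\varphi|^2$ and
$$\Psi_\pm(u,v)=\int_0^\infty\psi_\pm\big((u+vs)e^{-s}\big)\,ds .$$
For $\nu>0$ define
$$\mathcal K(\varphi,\nu)=\frac1{\pi^2}\sum_\pm\int_{\mathbb R}\left(\int_{\mathbb R}\log\left|\frac{1+\nu\Psi_\pm(u,v)}{1+\nu\Psi_\pm(u,0)}\right|e^{-u^2}du\right)\frac{dv}{v^2}. \tag{1.1}$$
We will see that the inner integral is nonnegative.

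To *clip* $\xi$ at $A$ is to replace it by the nearest point of $[-A,A]$. Let
$$A(p)=\min\{A\ge0:\mathbb P[|\xi|>A]\le p\},\qquad A^*=A(n^{-1}\log^2n).$$
Denote by $\varphi_n$ the characteristic function of $\xi$ clipped at $A^*$. The *effective degree* of $G_n$ is
$$\nu_n=\frac{n}{1+\log_+\big(\max_{k\le n}|\xi_k|/A^*\big)} .$$

**Theorem 1.1.** *For every nondegenerate law of $\xi$,*
$$\mathbb EN_n=\mathbb E\,\mathcal K(\varphi_n,\nu_n)+o(\log n).$$
*If $\mathbb E(\log_+|\xi|)^r<\infty$ for all $r>0$, and $\varphi$ is the characteristic function of $\xi$, then*
$$\mathbb EN_n=\mathcal K(\varphi,n)+o(\log n).$$

The second formula covers every law with a finite moment of some positive order. As a formal check, not used below, let $\psi_\pm$ be homogeneous of degree $\alpha$. After the substitution $v=uw$, the integral over $u$ gives a multiple of $\log\nu$, and the integral over $w$ is that of Logan and Shepp. For $\alpha=2$ the latter is $\int\log(1+w+w^2/2)\,w^{-2}dw=\pi$, which gives Kac's constant $2/\pi$.

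### 1.3. Random exponents

Theorem 1.1 rests on a comparison with a much smaller error. Let $m=\lfloor(n+1)/2\rfloor$, and let $s_1<s_2<\dots$ be the points of a Poisson process of intensity $1/2$ on $(0,\infty)$, independent of the coefficients. Put
$$F^\pm_n(t)=\sum_{j=1}^m\eta_j^\pm e^{-ts_j},\qquad \eta^\pm_j=\xi_{2j-2}\pm\xi_{2j-1}.$$
Let $M_n^\pm$ be the number of positive zeros of $F_n^\pm$. Let $N_n^+$ and $N_n^-$ be the numbers of roots of $G_n$ in $(0,1)$ and in $(-1,0)$.

**Theorem 1.2.** *For every nondegenerate law of $\xi$ and every $r\ge1$,*
$$\sup_n\mathbb E|N_n^\pm-M_n^\pm|^r<\infty .$$
*Moreover, $\mathbb EN_n=2\,\mathbb EM_n^++2\,\mathbb EM_n^-+O(1)$.*

Rescaling $t$ turns the exponents $s_j$ into independent uniform variables. Thus the arithmetic of the exponents $0,1,\dots,n$ affects only a bounded number of real roots, even for discrete laws. The coefficients are paired in order to retain the cancellation of their mean on the negative half-line.

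### 1.4. Logarithmic tails

Suppose, as in [10], that
$$\bar F(y)=\mathbb P[\log|\xi|>y]\ \text{ is regularly varying at }+\infty\text{ with index }-\alpha<0, \tag{1.2}$$
and choose $a_n$ with $n\bar F(a_n)\to1$.

**Theorem 1.3.** *Assume (1.2).*

1. *If $\alpha\ge1$ and $\mathbb P[\xi>x]/\mathbb P[|\xi|>x]\to q$ as $x\to\infty$, then*
$$\mathbb EN_n\sim\big(1+4q(1-q)\big)\frac{\alpha}{2\alpha-1}\,\log\left(\frac n{a_n}\int_0^{a_n}\bar F(y)\,dy\right).$$
2. *If $\alpha<1$, then $\sup_n\mathbb EN_n^2<\infty$.*

This answers three questions raised in [10].

- If $\bar F(y)\sim C/y$, then $\mathbb EN_n\sim(1+4q(1-q))\log\log n$, as conjectured in [10, Remark 1.13]. For other tails with $\alpha=1$ the order can differ. It is $\sqrt{\log n}$ when $\bar F(y)\sim y^{-1}e^{-\sqrt{\log y}}$.
- For $\alpha>1$ and $q=1/2$ we get $\frac{2\alpha-2}{2\alpha-1}\log n$. So the majorant recovers the result of [16] and extends it to all laws satisfying these conditions.
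- For $\alpha<1$, the means converge in the limit theorem [10, Corollary 1.11], as conjectured in [10, Remark 1.12].

### 1.5. Emergence of the formula

Put $x=\pm e^{-t}$. At a given $t$, either many terms of $G_n(x)$ matter, or only one or two do. In the first case, random exponents give the sum a density, so its zeros are robustly simple. In the second case, the zeros come from the majorant, which is in general position. Either way, a double zero is unlikely on the segment joining $G_n(\pm e^{-t})$ to $F_n^\pm(t)$. The failure probability decays with the size of the indices involved, and this gives Theorem 1.2.

For the infinite Poisson sum, the characteristic function of $(F,-tF')$ is $e^{-\Psi/2t}$. The integral over $t$ in the Kac–Rice formula is then a Frullani integral, which produces the logarithm in (1.1). A very large coefficient suppresses the zeros with $t\ll1/\nu_n$.

Several ingredients come from earlier work. The description of roots by two cancelling terms is from [10]. Descartes' rule was applied to partial sums by Bloch and Pólya [2], and to iterated partial sums by Söze [17]. Double roots are excluded through small values on a grid in [4]. The Fourier form of the Kac–Rice formula is used in [12], and the counting of edges follows Rényi and Sulanke [15].

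## 2. Notation and preliminaries

### 2.1. The two sums

Fix a sign $\omega\in\{+1,-1\}$ and drop it from the notation. Put $f(t)=G_n(\omega e^{-t})$ and $F=F_n^\omega$. If $\mathbb E\log_+|\xi|<\infty$, we also admit the degree $n=\infty$, and then consider $t>0$ only.

For $k<2m$ and $\theta\in[0,1]$ let
$$\lambda_k=s_{\lfloor k/2\rfloor+1},\qquad w_k=\theta e^{-tk}+(1-\theta)e^{-t\lambda_k}.$$
If $n$ is even, $\xi_n$ is unpaired and we set $w_n=\theta e^{-tn}$. Then
$$f_\theta(t)=\sum_k\omega^k\xi_kw_k$$
joins $f_0=F$ to $f_1=f$. We write
$$Y_k=\log|\xi_k|,\qquad b_k=|\xi_k|w_k,\qquad\mu=\max_kb_k .$$

Let $N(g;I)$ be the number of zeros of $g$ in $I$. Suppose that $g$ and $e$ are real analytic near a bounded interval $I$, and that no $g+\theta e$ with $0\le\theta\le1$ has a multiple zero in $I$. Then
$$|N(g;I)-N(g+e;I)|\le4. \tag{2.1}$$
Indeed, on a compact interval zeros can enter or leave only through the endpoints, where $g+\theta e$ is affine in $\theta$. Other intervals are exhausted by compact ones.

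### 2.2. Clipping and anticoncentration

Choose $p_0$ so that $\xi$ clipped at $A(p_0)$ is not constant. For $p\le p_0$, let $\hat\xi$ be $\xi$ clipped at $A=A(p)$, and let $v=\operatorname{Var}\hat\xi$. Then $v$ is bounded below, and $\mathbb E\hat\xi$ is within $\sqrt v$ of a median. Since $\mathbb P[|\xi|\ge A]\ge p$, we obtain
$$pA^2\le\mathbb E\hat\xi^2\le Cv. \tag{2.2}$$
We have $(\xi_0\pm\xi_1)^2\ge(\hat\xi_0\pm\hat\xi_1)^2$. The right side is at most $4A^2$ and has mean at least $2v$. Chernoff's bound therefore gives
$$\mathbb P\Big[\sum_{j\le J}\eta_j^2<Jv\Big]\le e^{-cJp}. \tag{2.3}$$

We use two inequalities of Esseen [6]. For a sum $X$ of independent variables $X_k$ with symmetrizations $\tilde X_k$, the quantity $\sup_z\mathbb P[|X-z|\le W]$ is bounded by each of
$$CW\int_{|u|\le1/W}|\mathbb Ee^{iuX}|\,du,\qquad C\Big(\sum_k\mathbb E\min(\tilde X_k^2/W^2,1)\Big)^{-1/2}.$$
By (2.2), the second bound shows that for real $c_1,\dots,c_J$ with $|c_k|\ge w$,
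$$\sup_z\mathbb P\Big[\Big|\sum_kc_k\xi_k-z\Big|\le A(p)w\Big]\le C(Jp)^{-1/2}. \tag{2.4}$$

Let $\mathsf M(X)$ be the supremum of the density of $X$. For independent variables, Bobkov and Chistyakov [3] proved that
$$\mathsf M\Big(\sum_kX_k\Big)^{-2}\ge e^{-1}\sum_k\mathsf M(X_k)^{-2}. \tag{2.5}$$

### 2.3. Scales

Fix $\gamma\in(0,10^{-5}]$. Constants may depend on $\gamma$, on the order of a moment, and on the law of $\xi$. In Sections 2–6 the law enters only through $p_0$, $A(p_0)$ and (2.2). The estimates there are thus uniform over all laws obtained by clipping $\xi$ at a level at least $A(p_0)$.

A *scale* is a power of two $K\ge K_0$, where $K_0$ is a large constant. Put
$$R=K^\gamma,\qquad H=H(K)=KR,\qquad L=R^{1/100},\qquad\ell=\sqrt{\log K},\qquad A_K=A(L/H).$$
An event is *$K$-likely* if it fails with probability at most $Ce^{-c\ell}$. This bound is smaller than any negative power of $\log K$. For $K\le n$ define
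$$u_K=\inf\Big\{u>0:\sum_{H<k<n}\mathbb P[|\xi|>A_Ke^{uk}]\le\ell\Big\},\qquad\tau_K=\max\Big(\frac{u_K}8,\frac1K\Big),$$
and $I_K=(\tau_K,\infty)$. For $K>n$ put $I_K=[0,\infty)$. The intervals $I_K$ increase with $K$ and exhaust the range of $t$. We call $I_{2K}\setminus I_K$ the *zone* of scale $K$. Let
$$\mathcal C_K=\{k:64H<k\le n,\ |\xi_k|>A_Ke^{\tau_Kk/4}\},\qquad\Sigma_K=\max_{j\le K}\Big|\sum_{k\le j}\omega^k\xi_k\Big| .$$
Comparing $k$ with $\lfloor k/32\rfloor$ shows that $\mathbb E|\mathcal C_K|\le32\ell$.

Let $\mathcal E_K$ be the event on which the following hold.

- **(E1)** $|s_j-2j|\le\frac12\max(j,K)^{2/3}$ for all $j$. Hence $|\lambda_k-k|\le\max(k,K)^{2/3}$.
- **(E2)** $|\mathcal C_K|\le100\ell$.
- **(E3)** If $H<n$, some $k\le H$ has $|\xi_k|\ge A_K$.
- **(E4)** If $u_K>0$, some $l\in(H,n)$ has $Y_l>\log A_K+u_Kl/2$.
- **(E5)** $\Sigma_K\ge K^{1/3}$.

It is $K$-likely, by Chernoff's bound, the definitions of $A_K$ and $u_K$, and (2.4). On $\mathcal E_K$ we have $\mu\ge A_Ke^{-2tH}$ when $H<n$. Therefore
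$$b_k\le A_Ke^{-tk/4}\le\mu e^{-tk/8}\qquad\text{for }t\ge\tau_K,\ k>64H,\ k\notin\mathcal C_K. \tag{2.6}$$

## 3. The main lemma

Call $t$ *binomial* if, for $\theta=0$, there is a set of at most two indices, with different exponents $\lambda_k$, such that:

- the remaining terms of $F(t)$ have moduli summing to at most $\mu/10$;
- if $F(t)=0$, then $F'(t)$ is nonzero and its sign is opposite to that of the term with the larger index.

**Lemma 3.1.** *For each scale $K\le n$ there is a $K$-likely event $\mathcal G_K\subset\mathcal E_K$ on which, for all $t$ in the zone of scale $K$ and all $\theta\in[0,1]$,*
$$|f_\theta(t)|+\frac{|f_\theta'(t)|}K\ge\max\Big\{K^{1/4},\ R^{-900}(1+tK)^2\Sigma_K,\ \mu e^{-R^{3/2}}\Big\}. \tag{3.1}$$
*Moreover, such a point $t$ is binomial if $t>1/K$. It is also binomial if $n>KR^{20}$ and, for $\theta=0$, $\mu\ge e^R\max_{k\le64H(2K)}|\xi_k|$.*

By (E5), the first term of the maximum is smaller than the second. The proof needs two preparations.

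### 3.1. Terms with small index

**Lemma 3.2.** *Let $R\le Q\le K^{1/1000}$ and $K\le X\le\min(n,KQ)$, where $X$ is odd or $X=n$. Put $g_\theta=\sum_{k\le X}\omega^k\xi_kw_k$. There are a $K$-likely event $\mathcal D$ and a function $S(t)$, both determined by $\xi_0,\dots,\xi_X$ and $(s_j)$, with the following properties on $\mathcal D$ for $0\le t\le1/K$ and $0\le\theta\le1$.*

*(a) $S$ is positive and changes by a bounded factor on intervals of length $1/X$. Also $b_k\le CS$ for $k\le X$, $\Sigma_K\le CQ^3S$, and $|g_\theta^{(r)}|\le CQ^{3+r}K^rS$ for $r=0,1,2$.*

*(b) $|g_\theta|+|g'_\theta|/K\ge Q^{-40}S$.*

*In addition, for fixed $t\in(0,1/K]$ and $\varepsilon>0$,*
$$\mathbb P\Big[\mathcal D,\ \min_\theta|g_\theta(t)|\le\varepsilon S(t)\Big]\le CQ^3(\varepsilon+K^{-1/8})/(tK). \tag{3.2}$$

*Proof.* Let $\hat\xi$ be $\xi$ clipped at $B=A(Q^2/K)$, with mean $\bar m$ and variance $v$. Call $\xi_k$ large if $|\xi_k|>B$. Put
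$$\sigma(t)^2=\sum_{2j-1\le X}\eta_j^2e^{-2ts_j},\qquad S(t)=\sigma(t)+K|\bar m|\,\mathbf 1_{\{\omega=1\}}.$$
Let $\mathcal D_0$ be the event that (E1) holds and:

- at most $3Q^3$ of $\xi_0,\dots,\xi_X$ are large, no pair contains two of them, and an unpaired $\xi_n$ is not among them;
- the partial sums of $\omega^k(\hat\xi_k-\bar m)$, $k\le X$, have modulus at most $Q\sqrt{Kv}$;
- $\sum_{j\le K/4}\eta_j^2\ge Kv/4$.

This event is $K$-likely by Chernoff's bound, Kolmogorov's inequality and (2.3).

On $\mathcal D_0$ we have $\sigma\ge c\sqrt{Kv}$, so $B$ and $\sqrt K|\bar m|$ are $O(\sigma)$ by (2.2). If $|\xi_k|\ge2B$, its pair satisfies $|\eta_j|\ge|\xi_k|/2$. Hence $b_k\le C\sigma$ for all $k\le X$.

Write $\xi_k=\bar m+(\hat\xi_k-\bar m)+(\xi_k-\hat\xi_k)$. The third parts contribute $O(Q^3X^r\sigma)$ to $g_\theta^{(r)}$. The function $x^re^{-tx}$ has variation $O(X^r)$ on $[0,2X]$. Summation by parts therefore bounds the contribution of the second parts by $O(QX^r\sigma)$, and likewise that of the first parts when $\omega=-1$. When $\omega=1$, the first parts contribute $O(|\bar m|X^{r+1})$, and for $r=0$ at least $cK|\bar m|$ in modulus. The same splitting bounds $\Sigma_K$. This proves (a), and also that
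$$|g_\theta(t)|<cS(t)\quad\text{implies}\quad S(t)\le CQ^3\sigma(t). \tag{3.3}$$

Next fix $t$. For paired indices, $|e^{-tk}-e^{-t\lambda_k}|\le K^{-1/4}e^{-t\lambda_k}$. So the first and third parts contribute at most $K^{-1/5}S$ to $g_1(t)-g_0(t)$. Given $(s_j)$, the second parts contribute a centered variable of variance at most $3Q\sqrt Kv$. By Chebyshev's inequality,
$$\mathbb P\big[\mathcal D_0,\ |g_1(t)-g_0(t)|>K^{-1/8}S(t)\big]\le K^{-1/8}. \tag{3.4}$$
The same argument applies to $(g_1'(0)-g_0'(0))/K$, with $S(0)$ on the right.

Let $J$ be the number of pairs in $g_0$, and condition on $s_{J+1}\ge K/2$. The points $(s_j,\eta_j)$, $j\le J$, then form an i.i.d. sample with uniform first coordinates. Cut $[0,s_{J+1}]$ into equal cells of length between $K/2$ and $K$, and condition on the coefficient and the cell of each point. This determines $\sigma(t)$ up to a bounded factor. The terms $\eta_je^{-ts_j}$ remain independent. By (2.5), $g_0(t)$ has conditional density at most $C/(tK\sigma(t))$. Similarly, $g_0'(0)/K$ has conditional density at most $C/\sigma(0)$. Together with (3.3) and (3.4), this proves (3.2) with $\mathcal D_0$ in place of $\mathcal D$.

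For (b), put $h=Q^{-20}$ and suppose that $|g_\theta(t)|+|g_\theta'(t)|/K<h^2S(t)$.

If $t\ge Q^{-10}/K$, take a grid of mesh $h/K$ in $[Q^{-10}/K,1/K]$. Taylor's formula and (a) give $|g_\theta|\le CQ^5h^2S$ at the grid point nearest to $t$. By (3.2), the probability that this happens at some grid point is at most $Ch^{-1}Q^{13}(Q^5h^2+K^{-1/8})\le CQ^{-2}$.

If $t<Q^{-10}/K$, then (a) and (3.3) give $|g_\theta'(0)|/K\le CQ^{-2}\sigma(0)$. By the estimates at $0$, this too has probability at most $CQ^{-2}$. Removing both events from $\mathcal D_0$ defines $\mathcal D$. ∎

### 3.2. Large coefficients

Put $X_0=64H(2K)$ and $y_*=\max_{k\le X_0}Y_k$. Define nondecreasing thresholds by $d_k=A_K$ for $k\le X_0$ and $d_k=A_{2K}e^{\tau_{2K}k/4}$ for $k>X_0$. Let
$$\mathcal P=\{k\le n:|\xi_k|>d_k\},$$
so that $\mathbb E|\mathcal P|\le CL$. For $y\in\mathbb R$, $t>0$ and $K^{-1/2}\le\delta\le1/2$, we claim that
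$$\mathbb E\,\#\{k\in\mathcal P:k\ge K,\ |Y_k-y-tk|\le\delta tk\}\le C\delta L. \tag{3.5}$$
In computing this mean we may replace all the $Y_k$ by a single variable $Y$. The indices satisfying the last inequality then form an interval of relative length $O(\delta)$. If one of them, $k$, has $d_k<e^Y$, then so does every smaller index. The count is thus at most $C\delta\,\#\{k\le n:d_k<e^Y\}$, which proves (3.5).

From now on $\delta=L^{-50}=R^{-1/2}$. The following statements hold simultaneously with probability at least $1-C/L$.

- **(P1)** $n\notin\mathcal P$, all elements of $\mathcal P$ are at least $H/L^2$, and $l-k\ge l/L^3$ for all $k<l$ in $\mathcal P$.
- **(P2)** There are no $y\in\mathbb R$ and $t>0$ such that three indices in $\mathcal P$ satisfy $|Y_k-y-tk|\le\delta tk$.
- **(P3)** There is no $t>0$ such that two indices $k>X_0$ in $\mathcal P$ satisfy $|Y_k-y_*-tk|\le10\delta tk$.

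For (P1), note that $\mathbb P[k\in\mathcal P]$ is nonincreasing, hence at most $CL/k$. The mean number of close pairs is therefore $O(1/L)$.

For (P2), assume (P1) and let $i<j<l$ be three such indices. Then $(l,Y_l)$ lies in a strip of relative width $C\delta L^3$ about the line through $(i,Y_i)$ and $(j,Y_j)$. Condition on $\xi_i$ and $\xi_j$, apply (3.5), and sum over $i$ and $j$. The result is $O(\delta L^6)$. The proof of (P3) is the same, with the line through $(0,y_*)$ and $(j,Y_j)$.

### 3.3. Proof of Lemma 3.1

Choose odd integers $X_1\in[KR^2/2,KR^2]$ and $X_2\in[KR^{20}/2,KR^{20}]$. We work on the intersection of $\mathcal E_K$, of $\mathcal E_{2K}$ if $2K\le n$, of (P1)–(P3), and of the events of Lemma 3.2 used below. Write $B_k=\omega^k\xi_kw_k$. For $k\in\mathcal P$, (E1) gives
$$\log b_k=Y_k-tk\big(1+O(K^{-1/3})\big),\qquad r_k:=-B_k'/B_k=k\big(1+O(K^{-1/3})\big).$$

*Two dominant terms.* Suppose first that
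$$t\ge\frac1{2K}\qquad\text{and}\qquad\sum_{k\notin\mathcal P}(1+k/K)\,b_k\le\mu e^{-L}. \tag{3.6}$$
Call $k\in\mathcal P$ active if $b_k\ge\mu e^{-\delta tk/2}$. By (P2), at most two indices are active. Since $\delta tk\ge L^{48}/2$ on $\mathcal P$, the inactive indices satisfy the bound in (3.6) as well.

If $|f_\theta(t)|\le\mu L^{-10}$, there must be two active indices $i<j$, with $b_i,b_j\ge\mu/2$. Then
$$f_\theta'=-r_if_\theta-(r_j-r_i)B_j+O(j\mu e^{-L}),\qquad r_j-r_i\ge j/(2L^3).$$
So $f'_\theta$ has the sign of $-B_j$, and $|f_\theta'|\ge K\mu$. Thus (3.6) implies that the left side of (3.1) is at least $\mu L^{-10}$. For $\theta=0$ it also implies that $t$ is binomial.

*Case 1: $t>1/K$.* Then $t\le u_K/8$, and (E4) gives $\mu\ge A_Ke^{2tH}$. Together with (2.6) at scale $2K$, this yields (3.6). By (P1), $\Sigma_K\le(K+1)A_K$, and (3.1) follows.

*Case 2: $t\le1/K$ and $n\le X_2$.* Apply Lemma 3.2(a) and (b) with $X=n$ and $Q=R^{20}$.

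In the remaining cases $n>X_2$, so that $1/(2K)\le t\le1/K$.

*Case 3: $\mu\ge e^{y_*+R}$.* Then (2.6) at scale $2K$ again yields (3.6). Since $\Sigma_K\le(K+1)e^{y_*}$, (3.1) follows.

*Case 4: $\mu<e^{y_*+R}$.* Apply Lemma 3.2 with $(X,Q)=(X_1,R^2)$ and with $(X_2,R^{20})$. Both functions $S$ are at least $e^{y_*-CR}$, and hence at least $\mu e^{-CR}$.

Call $k>X_1$ relevant if $b_k\ge k^{-3}e^{y_*-R^{3/2}}$. The other indices $k>X_1$ contribute at most $e^{-R}S$ to $f_\theta$ and to $f'_\theta/K$. By (2.6), a relevant index lies in $\mathcal P$. It satisfies
$$|Y_k-y_*-tk|\le R^{3/2}+3\log k+CK^{-1/3}tk\le10\delta tk .$$
By (P3), there is at most one relevant index. If there is none beyond $X_2$, then (3.1) follows from Lemma 3.2 with $X=X_2$.

Otherwise let $l>X_2$ be the relevant index. The last display gives $|Y_l-y_*-tl|\le R^{-18}tl$. Let $g_\theta$ and $S$ now refer to $X_1$, and suppose that the left side of (3.1) is at most $R^{-20}S$. Then $l\,b_l\le CKR^8S$ by Lemma 3.2(a). So $b_l$ and $|g_\theta(t)|$ are at most $CR^{-12}S$.

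Take a grid of mesh $R^{-18}/K$ in $[1/(2K),1/K]$. At the grid point $t'$ nearest to $t$,
$$|g_\theta(t')|\le CR^{-10}S(t')\qquad\text{and}\qquad|Y_l-y_*-t'l|\le CR^{-18}t'l .$$
For a fixed $t'$, the first event has probability $O(R^{-4})$ by (3.2). Given $\xi_0,\dots,\xi_{X_1}$ and $(s_j)$, the second occurs for some $l\in\mathcal P$ beyond $X_2$ with probability $O(R^{-18}L)$, by (3.5). Summing over the grid gives $O(LR^{-4})$.

We exclude this event from $\mathcal G_K$. The left side of (3.1) then exceeds $R^{-20}S$, which implies (3.1). The assertions about binomial points were obtained in Cases 1 and 3. ∎

## 4. Sign changes

Put
$$T_F(x)=\sum_{k<2m}\omega^k\xi_k(x-\lambda_k)_+,\qquad T_f(x)=\sum_{k\le n}\omega^k\xi_k(x-k)_+ .$$
For $g\in\{f,F\}$ and $t>0$ we have $g(t)=t^2\int_0^\infty T_g(x)e^{-tx}dx$. Let $\mathcal S(T;I)$ be the number of sign changes of $T$ on $I$. We use Descartes' rule in the following form [14, Part V, Problem 80]: inside its interval of convergence, the Laplace transform of a function has no more zeros than the function has sign changes.

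**Lemma 4.1.** *For $0<x_0<x_1\le\infty$,*
$$\mathbb E\,\mathcal S(T_F;[x_0,x_1])\le\log_+\frac{\min(x_1,n)}{x_0}+C .$$

*Proof.* Given that exactly $j<m$ of the points $s_i$ precede $x$, and given their coefficients, $T_F(x)$ is distributed as $x\sum_{i\le j}\eta_iU_i$ with independent uniform $U_i\in[0,1]$. Also $T_F'(x)=\sum_{i\le j}\eta_i=:D$. Unless all these coefficients vanish, $\sum\eta_iU_i-D/2$ has a symmetric unimodal density $p$, so that $|z|p(z)\le1/2$. The conditional Kac–Rice intensity of sign changes at $x$ is therefore at most $|D|p(D/2)/x\le1/x$. After $s_m$ the function is affine. The mean is thus at most $1+\int_{x_0}^{x_1}\mathbb P[s_m>x]\,dx/x$. ∎

**Lemma 4.2.** *Let $T$ be $T_f$ or $T_F$ for a finite degree $X\ge2$, plus a fixed affine function. Then $\|\mathcal S(T;[0,\infty))\|_r\le C\log^5X$ for each $r\ge1$, uniformly in the affine function.*

*Proof.* Let $x_j=2j$ for $f$ and $x_j=s_j$ for $F$. Call $[x_j,x_{j+1}]$ a step. A step contains at most two linear pieces, so it suffices to bound the number $Z$ of steps before the last knot that contain a zero of $T$. After any stopping step, $T$ is an affine function plus an independent copy of the original function. If $\mathbb EZ\le Z_0$ for all affine functions, the strong Markov property gives $\mathbb P[Z\ge k(2Z_0+1)]\le2^{-k}$. So it is enough to bound the mean.

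Put $D=\log^2X$, with $X$ large. The first $D^2$ steps contribute at most $D^2$. For $J\ge D^2$, consider the steps $j\in[J,2J)$. Let $\hat\xi$ be $\xi$ clipped at $A=A(D/J)$, with variance $v$, and put $W=D\sqrt{Jv}$. By Bernstein's inequality, (2.2) and (2.3), the following hold outside an event of probability $O(X^{-2})$:

- at most $10D$ of the first $4J+2$ coefficients exceed $A$ in modulus;
- the partial sums of $\omega^k(\hat\xi_k-\mathbb E\hat\xi)$ over these coefficients have modulus at most $W$;
- $\sum_{j<J}\eta_j^2\ge Jv/2$, $x_J\ge J$, and the steps considered have length at most $D$.

Between consecutive coefficients exceeding $A$, the slope $T'$ is a monotone function plus $O(W)$. The steps on which this monotone function exceeds a large multiple of $W$ in modulus form at most two runs. On each run $T$ is strictly monotone. Hence, apart from $O(D)$ steps, a zero in step $j$ forces $|T(x_j)|\le W_1:=CDW$. We show that this has probability $O(D^2/J)$. Summing over $j$ and over dyadic $J$ then proves the lemma.

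For $F$, condition on $s_j$ and on the unordered coefficients. By (2.5), $T(x_j)$ has density at most $C/(J\sqrt{Jv})$, as required.

For $f$, condition on the coefficients with odd index. It remains to bound the concentration of $\sum_{i\le j}i\xi_i$ at scale $W_1$. Write $\zeta=\xi_0-\xi_1$, $\bar z=\min(|z|,2A)$ and $\|x\|=\operatorname{dist}(x,2\pi\mathbb Z)$. Let $\rho(dz)$ be the probability measure proportional to $\bar z^2\,\mathbb P[\zeta\in dz]$, and note that $\mathbb E\bar\zeta^2\ge2v$. We use
$$|\mathbb Ee^{ix\xi}|\le e^{-\mathbb E(1-\cos x\zeta)/2},\qquad\sum_{i\le j}(1-\cos ix)\ge cJ\min(1,J^2\|x\|^2).$$
By Jensen's inequality, the characteristic function of the sum at $u$ has modulus at most
$$\int\exp\Big(-cJv\,\bar z^{-2}\min(1,J^2\|uz\|^2)\Big)\rho(dz)\le e^{-cD}+\int e^{-cJ^3v\|uz\|^2/\bar z^2}\rho(dz).$$
For fixed $z$, the integral of the last integrand over $|u|\le1/W_1$ is at most
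$$C\Big(1+\frac{|z|}{W_1}\Big)\frac{\bar z}{|z|J\sqrt{Jv}}\le\frac C{J\sqrt{Jv}},$$
because $A\le W_1$. Esseen's first inequality gives the bound $O(D^2/J)$. ∎

For $x_0\ge0$ and $t>0$ write $g^{[x_0]}(t)=t^2\int_{x_0}^\infty T_g(x)e^{-tx}dx$.

**Lemma 4.3.** *Let $g\in\{f,F\}$ and $z\in\mathbb R$. For each scale $K$ and each $r\ge1$, uniformly in $z$,*
$$\|N(g+z;I_K)\|_r\le C\log^5K. \tag{4.1}$$
*If $K\le n$, then on a $K$-likely event, for all $x_0\in\{1,2,4,\dots,K/2\}$,*
$$N(F^{[x_0]};I_K)\le\mathcal S(T_F;[x_0,128H])+100\ell+3. \tag{4.2}$$

*Proof.* Let $K\le n$ and $\tau=\tau_K$. We treat together $F^{[x_0]}$, with $T=T_F$, and $g+z$, with $x_0=0$ and $T=T_g+zx$. For $g=f$, read $\lambda_k=k$. Put
$$U(x)=\int_{x_0}^xT(y)e^{-\tau y}dy,\qquad x\ge x_0 .$$
For $t>\tau$, the function in question equals $t^2(t-\tau)\int_{x_0}^\infty U(x)e^{-(t-\tau)x}dx$. So its zeros in $I_K$ are bounded by the sign changes of $U$.

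By Rolle's theorem, $U$ has no more sign changes on $[x_0,128H]$ than $T$ has. On $[128H,\infty)$ it has at most two more than
$$P(x):=e^{-\tau x}\big(e^{\tau x}U\big)''=P_0+\sum_{\lambda_k\le x}\omega^k\xi_ke^{-\tau\lambda_k}.$$
On $\mathcal E_K$, the constant $P_0$ involves only coefficients with $k\le K$.

Work on $\mathcal E_K$. If $64H\ge n$, then $P$ is constant on $[128H,\infty)$. Otherwise, by (2.6), the indices $k>64H$ outside $\mathcal C_K$ contribute at most $A_Ke^{-2\tau H}$ in total. Up to this error, $P$ runs successively through at most $|\mathcal C_K|+1$ values.

Each of these values contains the terms with $H/2<k\le H$, whose weights are at least $e^{-2\tau H}$. Condition on everything else and apply (2.4). Each value exceeds $A_Ke^{-2\tau H}$ in modulus, except with probability $CL^{-1/2}$. So on a $K$-likely event, for all $x_0$ at once, $P$ has at most $100\ell$ sign changes on $[128H,\infty)$. This proves (4.2) and the same bound for $g+z$.

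If $K>n$, Descartes' rule gives $N(g+z;[0,\infty))\le\mathcal S(T;[0,\infty))+2$. Here a zero of order at least two at the origin is covered, because $T$ then has compact support.

For (4.1), let $K'$ be the first scale at least $K$ at which the event above holds or which exceeds $n$. Then $I_K\subset I_{K'}$, and $\mathbb P[K'>K'']\le Ce^{-c\sqrt{\log K''}}$ for $K''\ge K$. Sum over the values of $K'$, using the Cauchy–Schwarz inequality and Lemma 4.2. ∎

## 5. Proof of Theorem 1.2

Let $K_*$ be the least scale such that $\mathcal G_K$ and (4.2) hold at all scales $K\in[K_*,n]$. Then $\mathbb P[K_*\ge K]\le Ce^{-c\sqrt{\log K}}$. By (4.1) and the Cauchy–Schwarz inequality,
$$\mathbb E\,N(g;I_{K_*})^r\le\sum_K\|N(g;I_K)\|_{2r}^r\,\mathbb P[K_*=K]^{1/2}\le C,\qquad g\in\{f,F\}. \tag{5.1}$$
The complement of $I_{K_*}$ is the union of the zones of scales $K\ge K_*$. By Lemma 3.1, no $f_\theta$ has a multiple zero there. Hence (2.1) gives
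$$|N(f;(0,\infty))-N(F;(0,\infty))|\le4+N(f;I_{K_*})+N(F;I_{K_*}),$$
which proves the first assertion.

A root of $G_n$ at $\omega$ has multiplicity at most $1+N(f;I_{K_*})$. The multiplicity of a root at $0$ has a geometric tail. Finally, $x^nG_n(1/x)$ has the same law as $G_n$. This proves the second assertion. ∎

## 6. The majorant

Let $\zeta_j$ be the one of $\xi_{2j-2}$ and $\omega\xi_{2j-1}$ with the larger modulus, ties being broken by a fair coin. Call $t>0$ a *slope* if the index $j$ that maximizes $|\zeta_j|e^{-ts_j}$ changes at $t$. The slopes correspond to the rising edges of the least concave majorant of the points $(s_j,\log|\zeta_j|)$. Let $V(I)$ be the number of slopes in $I$. Let $\tilde V(I)$ count those at which the sign of the maximal term changes.

The right endpoint of a rising edge is a strict record of the sequence $|\xi_k|$. The number of such records with index in $(i,j]$ has mean at most $\log(j/i)+1$ and $L^r$-norm $O(\log j)$.

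**Lemma 6.1.** *If all points of a bounded interval $I$ are binomial, then $|N(F;I)-\tilde V(I)|\le2$.*

*Proof.* Where the second largest $b_k$ is less than $\mu/2$, there is neither a zero nor a slope. Consider a maximal subinterval on which it is at least $\mu/2$. The two largest terms keep their indices there, and their ratio is strictly monotone. Unless the subinterval reaches an end of $I$, it contains exactly one slope, and at its ends $F$ has the sign of the larger term.

If the two terms have the same sign, there is no zero. Otherwise there is exactly one, because $F'$ has the same sign at all zeros. Each end of $I$ causes an error of at most one. ∎

Let $n$ be finite, and divide the positions by $s_{m+1}$, rescaling the slopes accordingly. We obtain $m$ i.i.d. points with uniform positions in $[0,1]$. Let $h(y)=\mathbb P[\log|\zeta_1|>y]$. The probability that a point lies above the line $y+tx$ is
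$$\Lambda(y,t)=\frac1t\int_y^{y+t}h(z)\,dz .$$
Let $\chi(z,z')$ be the conditional probability that two points of heights $z$ and $z'$ carry opposite signs.

Replace the positions of two points of heights $z<z'$ by the intercept $y$ and the slope $t$ of the line through them. The Jacobian is $(z'-z)/t^3$. Therefore, for the rescaled slopes,
$$\mathbb E\tilde V(I)=\int_I\frac{dt}t\int_{\mathbb R}\varrho(y,t)\,m(m-1)\Lambda(1-\Lambda)^{m-2}|\partial_y\Lambda|\,dy, \tag{6.1}$$
where
$$\varrho(y,t)=\frac{\iint_{y<z<z'<y+t}(z'-z)\chi(z,z')\,dh(z)\,dh(z')}{\big(h(y)-h(y+t)\big)\int_y^{y+t}h}.$$

The same formula with $\chi=1$ gives $\mathbb EV(I)$. The numerator is then $\int_y^{y+t}(h(y)-h(z))(h(z)-h(y+t))\,dz$, so $0\le\varrho\le1$ in both cases. The inner integral in (6.1) averages $\varrho$ over an intercept $y_t$ for which $\Lambda(y_t,t)$ has the Beta$(2,m-1)$ law, possibly with loss of mass. In particular,
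$$\mathbb EV((\tau,\tau'])\le\log(\tau'/\tau). \tag{6.2}$$
This bound is invariant under rescaling, so it holds for the original slopes. It extends to $n=\infty$ by Fatou's lemma.

## 7. Proof of Theorem 1.1

### 7.1. Zeros in a range of $t$

Let $0\le\tau<\tau'$, with $\tau>0$ if $n=\infty$. Let $K_1$ be the least scale with $K_1\ge1/\tau$ or $K_1>n$. Put $x_1=128H(K_1)$ if $K_1\le n$, and $x_1=\infty$ otherwise. Let $x_0$ be the largest power of two not exceeding $\kappa^{1-500\gamma}$, where $\kappa=\max(1,\min(1/(2\tau'),n/2))$.

**Lemma 7.1.** *We have*
$$N(F;(\tau,\tau'])\le V((\tau,\tau'])\mathbf 1_{\{K_1\le n\}}+\mathcal S(T_F;[x_0,x_1])+N(F;I_{K_*})+C\sqrt{\log K_1}.$$

*Proof.* A point of $(\tau,\tau']$ outside $I_{K_1}\cup I_{K_*}$ lies in a zone of scale $K\ge K_1$ and exceeds $1/K$. It is therefore binomial, and Lemma 6.1 bounds the zeros among such points.

A point of $(\tau,\tau']$ in $I_{K_1}\setminus I_{K_*}$ lies in a zone of scale $K\ge\kappa$. Put $e=F-F^{[x_0]}=t^2\int_0^{x_0}T_F(x)e^{-tx}dx$. Since $|T_F(x)|\le x\Sigma_K$ on $[0,x_0]$,
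$$|e|+|e'|/K\le2(1+tK)^2(x_0/K)^2\Sigma_K\le2R^{-1000}(1+tK)^2\Sigma_K .$$
By (3.1) and (2.1), we may replace $F$ by $F^{[x_0]}$ on this part at a cost of $4$. Now apply (4.2), or Descartes' rule if $K_1>n$. ∎

By Lemma 4.1, (5.1) and (6.2), it follows that for $\tau>0$,
$$\mathbb EN(F;(\tau,\tau'])\le2\log(\tau'/\tau)+501\gamma\log K_1+C\sqrt{\log K_1}. \tag{7.1}$$

### 7.2. Passage to infinite degree

Fix $\varepsilon\in(0,1/10)$ and take $\gamma=10^{-5}\varepsilon$. We write $\approx$ when two quantities differ, for large $n$, by at most $\varepsilon\log n$ times an absolute constant. Let $\Phi$ be one of three sums:

- $F$, of degree $n$;
- $\hat F$, of infinite degree, with the coefficients clipped at $A^*$;
- $F_\infty$, of infinite degree, considered only when all logarithmic moments are finite.

The objects $Y_k$, $\tau_K$, $K_*$ and $V$ now refer to $\Phi$.

For $\hat F$ we have $u_K=0$ when $K\ge n$. When all logarithmic moments are finite, Markov's inequality gives
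$$\sum_{k>H}\mathbb P\big[Y_k>\log A_K+k/(4K)\big]=O(1/K), \tag{7.2}$$
so $\tau_K=1/K$ for large $K$. In all three cases, (4.1) gives $\|N(\Phi;(\tau,\infty))\|_2\le C\log^5(n+1/\tau)$. We may therefore discard events of probability $O(e^{-c\sqrt{\log n}})$, and we do so without further comment.

Let $K$ be the scale in $(n^{1-\varepsilon}/2,n^{1-\varepsilon}]$, and let $X\in[KR^2/2,KR^2]$ be odd. We may assume that $K_*\le K$, and that none of $\xi_0,\dots,\xi_X$ exceeds $A^*$ in modulus. We may also assume that some $|\xi_k|$ with $X<k\le n$ is at least $A^*$.

Let $F^\circ$ be the Poisson sum of degree $X$, and put $\mathcal M(\tau)=\mathbb EN(F^\circ;(\tau,\infty))$. By (7.1),
$$\mathcal M(\tau)\approx\mathcal M(\tau')\qquad\text{if }n^{-2}\le\tau\le\tau'\le n^{4\varepsilon}\tau. \tag{7.3}$$
The number $y=\log A_K$ is the same for the three sums. Define
$$t_*=\max\Big(\tau_K,\ 4\sup_{k>X}\frac{Y_k-y}k\Big).$$
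This variable is independent of $F^\circ$.

**Lemma 7.2.** *Uniformly in $\tau\ge t_0:=n^{-1-\varepsilon}$,*
$$\mathbb EN(\Phi;(\tau,\infty))\approx\mathbb E\mathcal M(\max(\tau,t_*)).$$
*For $\Phi=F$ this also holds with $\tau=0$.*

*Proof.* For $t>t_*$ and $k>X$ we have $b_k\le A_Ke^{-tk/4}\le\mu e^{-tk/8}$. So $\Phi-F^\circ$ and its derivative are at most $\mu e^{-R^2/20}$ in modulus. Such a point $t$ lies in $I_{K_*}$ or in a zone of scale less than $K$. By (3.1) and (2.1), the numbers of zeros of $\Phi$ and $F^\circ$ beyond $\max(\tau,t_*)$ differ by at most
$$4+N(\Phi;I_{K_*})+N(F^\circ;I_{K_*}).$$
This has bounded mean, as in (5.1), because $I_{K'}$ only grows when the degree is lowered.

It remains to show that the mean number of zeros of $\Phi$ in $(t_0,t_*]$ is $\approx0$, and that the same holds in $(0,t_0]$ for $\Phi=F$. The latter follows from Lemmas 7.1 and 4.1. The interval $(t_0,R/K]$ is covered by (7.1). This settles the case of $F_\infty$, where we may assume $t_*=1/K$ by (7.2). For the other two sums there are no strict records beyond the index $n$, and two intervals remain.

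Let $R/K<t\le t_*/16$. By (E4) or by the definition of $t_*$, some $l>H$ has $Y_l\ge y+4tl$. Hence $\mu\ge e^{y+R}$. Suppose that $t\notin I_{K_*}$, and let $K'$ be the scale of its zone. Either $t>1/K'$, or $K'<K/R$. In the second case, (P1) at scale $K$ gives $Y_k\le y$ for all $k\le64H(2K')$. In both cases $t$ is binomial by Lemma 3.1.

Also by (P1), the maximal term at $t$ has index greater than $K$. So by Lemma 6.1, the zeros in this interval are bounded by $2+N(\Phi;I_{K_*})$ plus the number of records with index in $(K,n]$. The mean of this bound is $\approx0$.

On $(t_*/16,t_*]$ apply Lemma 7.1. Here $x_1\le CKR$, so the function $T$ on $[x_0,x_1]$ is that of $F^\circ$. Every slope of $\Phi$ is a slope of $F^\circ$ or belongs to a record with index in $(X,n]$. Since $t_*$ is independent of $F^\circ$, Lemma 4.1 and (6.2) show that the mean is again $\approx0$. ∎

Put $\Delta=(\log A^*-y)/n\ge0$. The definition of $t_*$ and (E4) give
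$$\tfrac12(\nu_n^{-1}+\Delta)\le t_*\le8n^\varepsilon(\nu_n^{-1}+\Delta)\qquad\text{for }\Phi=F .$$
For $\Phi=\hat F$ the same holds with $\nu_n$ replaced by $n$. By Lemma 7.2 and (7.3), uniformly in $\tau\ge t_0$,
$$\mathbb EM_n^\omega\approx\mathbb E\mathcal M(\nu_n^{-1}+\Delta),\qquad\mathbb EN(\hat F;(\tau,\infty))\approx\mathcal M(\tau+n^{-1}+\Delta).$$

Let $E$ be an independent standard exponential variable, and define
$$\mathcal W(\Phi,\nu)=\mathbb EN\Big(\Phi;\Big(\frac1{2\nu E},\infty\Big)\Big)=\mathbb E\sum_{t>0:\ \Phi(t)=0}e^{-1/(2\nu t)} .$$
The values of $E$ outside $[n^{-\varepsilon},n^\varepsilon/2]$ contribute $o(1)$ when $\nu\le n$. Hence $\mathcal W(\hat F,\nu)\approx\mathcal M(\nu^{-1}+\Delta)$, uniformly in $\nu\le n$. Since $\varepsilon$ is arbitrary,
$$\mathbb EM_n^\omega=\mathbb E\,\mathcal W(\hat F,\nu_n)+o(\log n). \tag{7.4}$$
On the right, the deterministic function $\mathcal W(\hat F,\cdot)$ is evaluated at $\nu_n$.

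When all logarithmic moments are finite, Lemma 7.2 applies with $t_*=1/K$ to both $F$ and $F_\infty$. Both $\mathbb EM_n^\omega$ and $\mathcal W(F_\infty,n)$ are then $\approx\mathcal M(1/K)$, so
$$\mathbb EM_n^\omega=\mathcal W(F_\infty,n)+o(\log n). \tag{7.5}$$

### 7.3. Evaluation

Let $\Phi$ be $\hat F$ or $F_\infty$. Let $Z$ be an independent normal variable with density $\phi$ and characteristic function $e^{-u^2}$. By (3.1), no $\Phi-\theta Z$ has a multiple zero in a zone of scale at least $K_*$ and greater than $Z^4$. Arguing as in Section 5, with (4.1), we obtain
$$\mathcal W(\Phi,\nu)=\mathcal W(\Phi-Z,\nu)+O(1),$$
uniformly in $\nu$ and $n$. By the area formula,
$$\mathcal W(\Phi-Z,\nu)=\int_0^\infty e^{-1/(2\nu t)}\,\mathbb E\big[|t\Phi'(t)|\,\phi(\Phi(t))\big]\frac{dt}t .$$

Let $\Psi=\Psi_\omega$ correspond to the law of the coefficients of $\Phi$. The characteristic function of $\eta_1$ is $1-\psi_\omega$. The exponential formula for Poisson processes gives
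$$\mathbb Ee^{i(u\Phi(t)-vt\Phi'(t))}=e^{-\Psi(u,v)/(2t)} .$$
Insert $|x|=\frac1\pi\int(1-\cos vx)v^{-2}dv$. The integrand is nonnegative, so the $v$-integral may be taken outside. Now apply Fourier inversion to $\phi$ and substitute $s=1/(2t)$. We find that $\mathcal W(\Phi-Z,\nu)$ equals
$$\frac1{2\pi^2}\int_{\mathbb R}\frac{dv}{v^2}\int_0^\infty\frac{ds}s\,e^{-s/\nu}\int_{\mathbb R}e^{-u^2}\operatorname{Re}\big(e^{-s\Psi(u,0)}-e^{-s\Psi(u,v)}\big)du .$$

We have $\operatorname{Re}\Psi\ge0$, and the logarithmic moment gives $|\Psi(u,v)|\le C_\Phi(1+|u|+|v|)$. So the integrals over $s$ and $u$ may be interchanged. By Frullani's formula, the integral over $s$ is
$$\log\left|\frac{1+\nu\Psi(u,v)}{1+\nu\Psi(u,0)}\right| .$$
Thus $2\sum_\omega\mathcal W(\Phi-Z,\nu)$ is the integral (1.1). Together with (7.4), (7.5) and Theorem 1.2, this proves Theorem 1.1. ∎

## 8. Proof of Theorem 1.3

By Theorem 1.2, it is enough to study $F$ with $n=2m-1$. We use the theorems of Karamata and Potter [1]. Note that $h\sim2\bar F$.

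Let $\bar Y=\max_kY_k$. The event $\bar Y<n^{1/(2\alpha)}$ has probability $O(e^{-n^c})$ and will be ignored. Let $J$ be the number of points with $\log|\zeta_j|\ge\bar Y/2$. Generate the heights from uniform variables and condition on the highest point. Then $J-1$ is dominated by a binomial variable of mean $Cmh(\bar Y)$. Since $mh(\bar Y)$ has bounded moments, so does $J$.

### 8.1. Reduction to the majorant

We first show that
$$\|N(F;(0,\infty))-\tilde V((0,\infty))\|_2\le C. \tag{8.1}$$

Take $\gamma<1/(4\alpha)$. Then $R=o(\log A_K)$. If $2H<n$, regular variation gives
$$\sum_{H<k\le2H}\mathbb P\big[|\xi|>A_Ke^{16k/K}\big]\ge L/2>\ell,$$
so that $\tau_K\ge2/K$. Let $K_1$ now be the least scale with $2H(2K_1)\ge n$. A point $t>1/K_1$ in the zone of scale $K$ then satisfies $t>1/K$. Hence all points $t>1/K_1$ outside $I_{K_*}$ are binomial, and Lemma 6.1 applies to them.

The number of zeros in $I_{K_*}$ has bounded moments by (5.1). The same is true of the number of slopes there. Indeed, by (2.6) and (E2), it is at most $100\sqrt{\log K_*}+1$ plus the number of records up to the index $64H(K_*)$.

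On $[0,1/K_1]$ apply Lemma 3.2 with $K=K_1$, $X=n$ and $Q=R^2$. On its event, $S\ge e^{\bar Y-CR}$, and $R=o(\bar Y)$. By part (b) and (2.1), deleting all pairs with $\log|\zeta_j|<\bar Y/2$ changes the number of zeros by at most $4$. The remaining sum has fewer than $J$ zeros, by Descartes' rule. The number of slopes in this interval is also at most $J$. The exceptional event is negligible by (4.1) and the bound on records. This proves (8.1).

From now on, positions are rescaled to $[0,1]$ as in Section 6. Let $s_0$ be the position of the first point with $|\zeta_j|\ge1$. The number $J_0$ of points with position at most $2s_0$ has bounded moments. If an edge of slope at least $t$ has right endpoint $(s,z)$ with $s>2s_0$, then $z\ge t(s-s_0)\ge ts/2$. Therefore
$$V([t,\infty))\le J_0+\#\{\text{points }(s,z):z\ge ts/2\}. \tag{8.2}$$

### 8.2. Proof in the case $\alpha<1$

There are at most $J$ slopes below $\bar Y/2$. Apply (8.2) with $t=\bar Y/2$. Given the highest point, the last count in (8.2) is dominated by one plus a binomial variable of mean
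$$m\int_0^1h(\bar Yx/4)\,dx\le Cmh(\bar Y).$$
So $V((0,\infty))$ is bounded in $L^2$. The claim follows from (8.1) and Section 5.

### 8.3. Proof in the case $\alpha\ge1$

Put $t_-=a_n$ and $t_+=n\int_0^{a_n}\bar F$. Then $t_+/t_-\to\infty$. We first check that slopes outside $[t_-,t_+]$ contribute $O(1)$ to the mean.

By (8.2),
$$\mathbb EV([t_+,\infty))\le C+\frac{2m}{t_+}\int_0^{t_+}h .$$
This is bounded, because Potter's bound gives $\int_{a_n}^{t_+}\bar F\le C(a_n/n)(t_+/t_-)^{1/2}\le Ct_+/n$.

Now consider an edge of slope $t\le t_-$ and intercept $y$. If $y>t$, both of its endpoints are counted by $J$. If $y\le t\le1$, then $\bar Y\le2$, which we have excluded. If $y\le t$ and $t\ge1$, then $\Lambda(y,t)\ge h(2t)$. By (6.1) and Markov's inequality, the mean number of these last edges is at most
$$C\int_1^{a_n}\frac{dt}{t\,m\,h(2t)}=O(1).$$

It remains to evaluate (6.1) on $[t_-,t_+]$. Let $q_\omega=q$ for $\omega=1$, and $q_\omega=1/2$ for $\omega=-1$. The tails of $\log|\zeta_1|$ on $\{\zeta_1>0\}$ and on $\{\zeta_1<0\}$ are $(q_\omega+o(1))h$ and $(1-q_\omega+o(1))h$. As $y\to\infty$ and $t/y\to\infty$, Karamata's theorem gives
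$$t\,h(y+t)=o\Big(\int_y^{y+t}h\Big),\qquad\frac{\int_y^{y+t}h^2}{h(y)\int_y^{y+t}h}\to\frac{\alpha-1}{2\alpha-1}.$$
Writing $z'-z=\int\mathbf 1_{\{z\le x<z'\}}dx$ in the numerator of $\varrho$, we conclude that
$$\varrho(y,t)\to2q_\omega(1-q_\omega)\frac\alpha{2\alpha-1}.$$

Fix $B\ge1$ and let $Dt_-\le t\le t_+/D$. For large $n$,
$$m\Lambda(B,t)\ge c_BD,\qquad m\Lambda(t/B,t)\le mh(Da_n/B)\le2(B/D)^\alpha .$$
The variable $m\Lambda(y_t,t)$ is tight in $(0,\infty)$. So $B<y_t<t/B$ with probability close to one when $D$ is large, uniformly in $t$. By (6.2), the two remaining ranges of $t$ contribute at most $2\log D$. Letting $n$, then $D$, then $B$ tend to infinity, we obtain
$$\mathbb E\tilde V((0,\infty))=\Big(2q_\omega(1-q_\omega)\frac\alpha{2\alpha-1}+o(1)\Big)\log\frac{t_+}{t_-}.$$
Since $2\sum_\omega2q_\omega(1-q_\omega)=1+4q(1-q)$, the theorem follows from (8.1) and Theorem 1.2. ∎
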